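# ON FOLIATED FLAG STRUCTURES IN HIGHER TEICHMÜLLER THEORY

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We characterize the $\Theta$-positive representations of a closed surface group as the holonomies of foliated geometric structures on closed manifolds, in every simple Lie group beyond the classical cases $\mathrm{PSL}_2(\mathbb R)$ and $\mathrm{PSL}_3(\mathbb R)$. The structures are modelled on the full flag manifold, the manifolds fiber over the unit tangent bundle $\mathrm T^1S$, and the one requirement is that each stable leaf develop onto a slit Schubert hypersurface. In particular, the Hitchin components of a split group with $N$ positive roots form the moduli space of such structures on $\mathrm T^1S\times \mathbb S^{N-3}$.

The Hitchin components of $\mathrm{PSL}_2(\mathbb R)$, $\mathrm{PSL}_3(\mathbb R)$ and $\mathrm{PSL}_4(\mathbb R)$ parametrize geometric structures that can be recognized by their shape. These are hyperbolic structures, convex projective structures [4], and properly convex foliated projective structures [9]. Hitchin [12] asked for the geometric meaning of his components in every split real group, and the question extends to the larger family of $\Theta$-positive representations [11, 20]. We give a single answer for the whole family.

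Let $S$ be a closed oriented hyperbolic surface with fundamental group $\Gamma$. Let $G$ be a connected, center-free, simple real Lie group with a $\Theta$-positive structure, other than $\mathrm{PSL}_2(\mathbb R)$ and $\mathrm{PSL}_3(\mathbb R)$. Write $X$ for its full real flag manifold, $P$ for the parabolic subgroup of type $\Theta$, and $U$ for the unipotent radical of $P$. Put $N=\dim X$ and $n=\dim U$.

A root $\alpha\in\Theta$, fixed in §2.2, singles out a $P$-orbit of codimension one in $X$. We call its translates *Schubert hypersurfaces*. Each is fibered by *rulings*, which are copies of $\mathbb R^{n-1}$, over a closed connected manifold $Y$. Each also carries a *height function* $\varphi_\delta$ for every $\delta\in\Theta-\{\alpha\}$, well defined up to an affine map (§3.1).

**Definition** (Slit Hypersurface). *A* slit hypersurface *is the complement, in a Schubert hypersurface, of the image of a proper topological embedding $k$ of $Y\times\mathbb R$ such that:*

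1. *$k(\upsilon,\cdot)$ lies in the ruling over $\upsilon$, for each $\upsilon\in Y$;*
2. *$\varphi_\delta\circ k(\upsilon,\cdot)$ is a homeomorphism of $\mathbb R$, for each $\upsilon\in Y$ and $\delta\in\Theta-\{\alpha\}$;*
3. *if $G=\mathrm{PSL}_{2m+1}(\mathbb R)$, then $k$ projects to a strictly convex curve in the affine plane $\Pi$ of §3.1.*

Let $M$ be a closed manifold with a fiber bundle $M\to\mathrm T^1S$, and let $\widehat M$ be its pullback to $\mathrm T^1\mathbb H^2$. The *leaf* $\widehat M_x$ of $x\in\partial\Gamma$ is the preimage of the set of unit vectors pointing to $x$.

**Definition** (Schubert-Foliated Structure). *A* Schubert-foliated flag structure *on $M$ is a representation $\rho:\Gamma\to G$ and a $\rho$-equivariant local homeomorphism $\mathrm{dev}:\widehat M\to X$ that maps each leaf homeomorphically onto a slit hypersurface.*

Two structures are equivalent if they differ by an element of $G$ and a $\Gamma$-equivariant homeomorphism matching the leaves. Let $\mathcal D(S,G,\Theta)$ be the space of equivalence classes, over all $M$, with the quotient of the compact-open topology.

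**Theorem A** (Moduli). *Holonomy is a homeomorphism from $\mathcal D(S,G,\Theta)$ onto the space of conjugacy classes of $\Theta$-positive representations $\Gamma\to G$.*

The topology of $M$ is not prescribed by the definition. It is forced:

**Theorem B** (Topology). *A manifold with a Schubert-foliated flag structure is homeomorphic to an $\mathbb S^{n-3}$-bundle over a $Y$-bundle over $\mathrm T^1S$.*

The two best known families of positive representations give the following.

**Corollary C** (Hitchin Representations). *Let $G$ be split, with $N$ positive roots. The Hitchin components of $G$ form the moduli space of Schubert-foliated flag structures on $\mathrm T^1S\times\mathbb S^{N-3}$.*

For example, the manifold is $\mathrm T^1S\times\mathbb S^{3}$ for $G_2$ and $\mathrm T^1S\times\mathbb S^{117}$ for $E_8$.

**Corollary D** (Maximal Representations). *Let $G$ be Hermitian of tube type and of rank at least two. A representation $\Gamma\to G$ is maximal if and only if it is the holonomy of a Schubert-foliated flag structure.*

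In Cor. D, conditions (2) and (3) are vacuous, so the slits are subject only to a topological condition.

**1.1. Remarks.** No discreteness or dynamical property of $\rho$ is assumed, and neither is continuity in $x$ of the hypersurface containing $\mathrm{dev}(\widehat M_x)$. In contrast to [9, 18], we do not mark a second foliation modelled on the geodesic flow. Such a foliation is produced in the proof. We do require, as part of the definition, that the holonomy factor through $\Gamma$.

Our manifolds are not constructed as quotients of domains of discontinuity. Different leaves may cross in $X$, and a point of $X$ has one preimage for each leaf whose image contains it.

**1.2. Context and Related Work.** Guichard–Wienhard [10] and Kapovich–Leeb–Porti [13] attach closed locally homogeneous manifolds to Anosov representations by means of domains of discontinuity. Wienhard [20, §5] isolates two difficulties that remain. One is to identify the manifolds, and the other is to describe synthetically which structures have holonomy in a higher Teichmüller space. Thms. B and A resolve both for the structures introduced here.

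For domains of discontinuity in projective space, the topological problem was treated by Alessandrini–Davalo–Li [1]. Synthetic descriptions are known for maximal representations in $\mathrm{SO}(2,q)$ [5] and $\mathrm{Sp}_{2r}(\mathbb R)$ [6], using fibrations over $S$. Among split groups of rank at least three, [17] records $\mathrm{PSL}_4(\mathbb R)$ as the only one where both problems had been solved. We know of no earlier description for the Hitchin components of $F_4,E_6,E_7,E_8$, or one that is uniform in $G$.

The closest work is that of Guichard–Wienhard [9] and Nolte [16] on $\mathrm{PSL}_4(\mathbb R)$, and of Nolte–Riestenberg [18] on $\mathrm{SL}_3(\mathbb R)$. In [9, 16] the osculating planes of the limit curve cross in one component of the domain of discontinuity, but they foliate a three-sheeted cover of it. Our construction starts from this way of separating crossing leaves. Lemma A.1 adapts an argument of Labourie [15], Pozzetti–Sambarino–Wienhard [19] and Zhang–Zimmer [21] that derives tangency from hyperconvexity.

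**1.3. Outline, Sketch of Central Proof.** We recall background in §2 and study a single Schubert hypersurface in §3. In §4 we show that the hypersurfaces of a positive curve sweep through $X$ without backtracking, so that their disjoint union is locally homeomorphic to $X$. Removing one line from each ruling makes the action of $\Gamma$ proper and cocompact.

The converse occupies §5. The leaves determine an equivariant curve of flags, and the absence of backtracking confines one of its projections to a cone field. For Hermitian groups this nearly finishes the proof. In general we must also control the other roots, and for this we show that $\rho$ is Anosov. Spheres linking the slit are nested, which forces the level sets of a height function to shadow geodesics. A projective coordinate transverse to the leaves shows that these geodesics all run to the point labelling the leaf. The slit is then a projection of the limit curve, and its monotonicity gives positivity.

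The theorems are deduced in §6. Three lemmas on curves are proved in the appendix.

## 2. Notations & Reminders

**2.1. Surface Groups.** We identify $\partial\Gamma$ with the oriented circle $\partial\mathbb H^2$. For $v\in\mathrm T^1\mathbb H^2$, write $v^\pm$ for the endpoints of its geodesic and $v_t$ for its image under the geodesic flow. Each $\gamma\ne e$ has attracting and repelling points $\gamma^\pm$, and attracting points are dense. The action of $\Gamma$ on distinct triples in $\partial\Gamma$ is proper and cocompact.

We use one standard dynamical fact. A continuous additive cocycle over a flow on a compact space that tends to $-\infty$ along every forward orbit does so at a uniform linear rate.

**2.2. Positive Structures.** Let $\Delta$ be the simple restricted roots, let $B,B^-$ be the opposite minimal parabolic subgroups, and write $X=G/B^-$. Let $P=LU\supset B$, where the Levi factor $L$ has simple roots $\Delta-\Theta$. A *flag* will mean a point of $G/P$. Let $a_0$ and $b_0$ be the transverse flags fixed by $P$ and by its opposite $LU^-$.

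Grouping roots by their $\Theta$-coefficients gives a grading $\mathfrak u=\bigoplus\mathfrak u_\mu$. The pieces $\mathfrak u_\delta$ ($\delta\in\Theta$) are irreducible under $L^\circ$ and generate $\mathfrak u$. Let $\mathfrak n_\delta$ be the sum of the $\mathfrak u_\mu$ in which $\delta$ occurs. It is the ideal generated by $\mathfrak u_\delta$, and it is the nilradical of a maximal parabolic subgroup $P_\delta$. The Killing form identifies it with $(\mathfrak g/\mathfrak p_\delta)^*$. We write $a_\delta$ for the image of a flag $a$ in $G/P_\delta$.

There are four families of positive structures [11]. We choose $\alpha$ as follows.

| $G$ | $\Theta$ | $\alpha$ |
|---|---|---|
| split | $\Delta$ | a simple root of minimal length |
| Hermitian of tube type | the long simple root | that root |
| locally $\mathrm{SO}(p,q)$, $2<p<q$ | $\alpha_1,\dots,\alpha_{p-1}$ | $\alpha_{p-1}$ |
| restricted root system $F_4$ | the long simple roots | the one adjacent to $\Delta-\Theta$ |

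Let $\delta\mapsto\delta^*$ be the opposition involution. We also require $\alpha^*=\alpha$, which is possible unless $G=\mathrm{PSL}_{2m+1}(\mathbb R)$. In that case $\alpha$ is a middle root. If $\Theta\neq\{\alpha\}$, fix a root $\beta\in\Theta$ adjacent to $\alpha$. Inspection of the list gives:

- **(R1)** $\dim\mathfrak g_\delta=1$ for $\delta\in\Theta$, and $\mathfrak u_\delta=\mathfrak g_\delta$ for $\delta\ne\alpha$.
- **(R2)** $\mathfrak u_{\alpha+2\delta}=0$ for every $\delta\in\Theta$.
- **(R3)** If $\Theta=\{\alpha\}$, then $U$ is abelian and $n\geq3$. Otherwise $n\ge4$, and the bracket $\mathfrak u_\alpha\otimes\mathfrak u_\beta\to\mathfrak u_{\alpha+\beta}$ is an isomorphism.

We use the following results of Guichard–Wienhard [11].

- **(P1)** For $\delta\in\Theta$, the space $\mathfrak u_{\pm\delta}$ contains a nonzero, closed, convex, $L^\circ$-invariant cone $c_{\pm\delta}$ that contains no line. This cone is unique up to sign and has nonempty interior.
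- **(P2)** For any choice of signs, let $U_{\ge0}$ be the closed semigroup generated by the $\exp c_\delta$, and let $U_{>0}$ be its interior. Then $u\in U_{\geq0}$ lies in $U_{>0}$ if and only if $ub_0$ is transverse to $b_0$. The same holds for $U^-$ and $a_0$.

**2.3. Positive and Anosov Representations.** Call a continuous map $\xi:\partial\Gamma\to G/P$ *positive* if for each $z\in\partial\Gamma$, after applying an element of $G$ and choosing signs,
$$\xi(z)=a_0,\qquad \xi(t)=u(t)b_0\ \ (t\neq z),\qquad u(s)^{-1}u(t)\in U_{>0}\ \ (s<t).$$
A representation is *$\Theta$-positive* if it has an equivariant positive map. By Guichard–Labourie–Wienhard [8], it is then $\Theta$-Anosov with limit map $\xi$, and positivity is an open condition. Positive representations form a union of connected components [2]. They are the Hitchin representations in the first family [7] and the maximal representations in the second [3].

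Given an equivariant map $\xi$, let $\mathfrak u^x$ be the nilradical of the stabilizer of $\xi(x)$. The spaces $\mathfrak u_\delta$ and $\mathfrak u_{\alpha+\beta}$ are subquotients of the $P$-module $\mathfrak u$, so they define subquotients of $\mathfrak u^x$, for which we keep the same names. Suppose $\xi$ is the limit map of a $\Theta$-Anosov representation. Then, by definition, any continuous $\Gamma$-invariant family of norms $\|\cdot\|_v$ on $\mathfrak u^{v^+}$ satisfies
$$\|Z\|_{v_t}\le \mathrm{const}\cdot e^{-ct}\|Z\|_v\qquad(t\ge0)\tag{2.1}$$
for some $c>0$. The limit map sends distinct points to transverse flags, and it varies continuously with $\rho$ [10].

**Theorem 2.1** (Kassel–Potrie [14]). *Suppose there is $c>0$ such that, for all $\gamma\in\Gamma$ and $\delta\in\Theta$, the value of $\delta$ on the Jordan projection of $\rho(\gamma)$ is at least $c$ times the translation length of $\gamma$. Then $\rho$ is $\Theta$-Anosov.*

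## 3. The Shape of a Schubert Hypersurface

**3.1. Rulings, Heights and Cores.** Let $p_0=s_\alpha B^-\in X$, let $C=Pp_0$, and put $C(ga_0)=gC$. These are the Schubert hypersurfaces.

The stabilizer of $p_0$ in $P$ is $(L\cap B^-)\exp\mathfrak g_\alpha$. So $C$ has dimension $N-1$ and fibers over the closed connected manifold $Y=L/(L\cap B^-)$. The fibers are the $U$-orbits, and these are the rulings.

The stabilizer in $U$ of $p=ulp_0$ has Lie algebra $\ell_p=\mathrm{Ad}(ul)\mathfrak g_\alpha$. Its image in $\mathfrak u/[\mathfrak u,\mathfrak u]$ is the line $\bar\ell_p=\mathrm{Ad}(l)\mathfrak g_\alpha\subset\mathfrak u_\alpha$, which depends only on the ruling. Add to $[\mathfrak u,\mathfrak u]$ a complement of $\bar\ell_p$ in $\bigoplus_\delta\mathfrak u_\delta$. The map $Z\mapsto\exp(Z)lp_0$ is a diffeomorphism from the resulting ideal onto the ruling.

When $\dim\mathfrak u_\delta=1$, let $\varphi_\delta:U\to\mathfrak u_\delta\cong\mathbb R$ be the quotient homomorphism, and put $\varphi_\delta(ub_0)=\varphi_\delta(u)$. For $\delta\ne\alpha$, the formula $\varphi_\delta(ulp_0)=\varphi_\delta(u)$ defines the height function on $C$. The group $P$ changes these functions by affine maps. So for every flag $a$ they are defined, up to affine maps, on $C(a)$ and on the flags transverse to $a$.

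The *core* of a transverse pair $(a,b)=g(a_0,b_0)$ is
$$\kappa(a,b)=gLp_0\subset C(a).$$
It meets each ruling once, and each height $\varphi_\delta$ takes the constant value $\varphi_\delta(b)$ on it.

If $G=\mathrm{PSL}_{2m+1}(\mathbb R)$, then $C=U/\exp\mathfrak g_\alpha$. The group $U$ maps onto the Heisenberg group with root vectors $e_\alpha$, $e_\beta$ and $e_{\alpha+\beta}=[e_\alpha,e_\beta]$. Hence $C$ maps onto the quotient $\Pi$ of that group by $\exp\mathfrak g_\alpha$. This is an affine plane with coordinates $(s,t)\mapsto\exp(se_\beta+te_{\alpha+\beta})$, and $P$ acts on it by affine maps.

**3.2. Conormals.** By (R1), for $\delta\in\Theta$ the fundamental representation $V_\delta$ of highest weight $\omega_\delta$ is defined over $\mathbb R$. The group $P$ fixes its highest weight line and $B^-$ fixes a complementary hyperplane. Pairing translates of the two gives a section $f_\delta(a,p)$ of a line bundle on $G/P\times X$, which we treat locally as a function.

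Put $f=f_\alpha$ and $H(a)=\{p\mid f(a,p)=0\}$. By the Bruhat decomposition, the complexification $H(a)_{\mathbb C}$ is an irreducible hypersurface in which $C(a)_{\mathbb C}$ is Zariski open, and $f(a,\cdot)$ vanishes to first order along $C(a)$. So near a pair with $p\in C(a)$, the conditions $p'\in C(a')$ and $f(a',p')=0$ agree.

The value $f(ga_0,p_0)$ is the component of weight $\omega_\alpha-\alpha$ in the image under $g$ of a highest weight vector. Its differential at $a_0$ is therefore proportional to $e_\alpha\in\mathfrak g_\alpha\subset(\mathfrak g/\mathfrak p_\alpha)^*$. For $p=gp_0$ with $g\in P^\circ$, the differential of $f(\cdot,p)$ at $a_0$ is proportional to
$$\theta_p=\mathrm{Ad}(g)e_\alpha\in\mathfrak n_\alpha.$$

The line $\mathfrak g_\alpha$ is the lowest weight space of $\mathfrak u_\alpha$, so $e_\alpha$ lies in one of the cones $\pm c_\alpha$. Hence $\theta_p$ is well defined up to a positive factor. The $\theta_p$ span a $P^\circ$-submodule containing $\mathfrak u_\alpha$, so they span $\mathfrak n_\alpha$. By (P1) we may normalize
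$$c_{-\alpha}=\{Z\in\mathfrak u_{-\alpha}\mid\theta_p(Z)\ge0\text{ for all }p\in C\}.$$
The next lemma is the reason for our choice of $\alpha$.

**Lemma 3.1** (Cone Lemma). *If $Z\in\mathfrak g/\mathfrak p_\alpha$ satisfies $\theta_p(Z)\ge0$ for all $p\in C$, then $Z\in c_{-\alpha}$.*

*Proof.* These $Z$ form a closed, convex, $P^\circ$-invariant cone $\mathcal C$ containing no line. Suppose $\mathcal C\not\subset\mathfrak u_{-\alpha}$. Rescaling by the center of $L^\circ$ and passing to a limit gives a nonzero $Z\in\mathcal C\cap\mathfrak u_{-\mu}$ with $\mu\ne\alpha$. Choose one with $\mu$ of minimal height.

Since $\mathfrak u_\alpha$ generates the ideal $\mathfrak n_\alpha$, the vectors of $\mathfrak g/\mathfrak p_\alpha$ killed by $\mathfrak u$ lie in $\mathfrak u_{-\alpha}$. So there are $\delta\in\Theta$ and $W\in\mathfrak u_\delta$ for which the polynomial $t\mapsto\exp(t\,\mathrm{ad}W)Z$ has degree $j\ge1$. It takes values in $\mathcal C$, so its leading coefficient lies in $\mathcal C\cap(-1)^j\mathcal C$. Thus $j$ is even.

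The leading coefficient has weight $-(\mu-j\delta)$, so $\mu=\alpha+j\delta$ by minimality. Then $(\mathrm{ad}W)^{j-2}Z$ is a nonzero vector of weight $-(\alpha+2\delta)$, contrary to (R2). □

**3.3. Transverse Circles.** Consider the orbit of $p_0$ under the rank one subgroup generated by $\mathfrak g_{\pm\alpha}$. It is a circle, and its translates fiber $X$. Let $\mathbb L_p$ be the one through $p$. These circles carry invariant projective structures, and $f(a,\cdot)$ restricts to a linear form on each.

If $p\in C(a)$, this form is nonzero on $\mathbb L_p$. So for $a'$ near $a$, the function $f(a',\cdot)$ has a single zero $\psi_p(a')\in\mathbb L_p$. The differential of $\psi_p$ at $a$ is a nonzero multiple of $\theta_p$. The stabilizer of $(a,p)$ acts on the lines $\mathrm T_p\mathbb L_p$ and $\bar\ell_p$ by inverse characters.

**3.4. Recovering the Flag.** A slit hypersurface determines the flag it came from.

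**Lemma 3.2** (Flag Recovery). *Let $\Omega$ be a slit hypersurface in $C(a)$. If $\Omega\subset H(a')$ then $H(a')=H(a)$. If $\Omega\subset C(a')$ then $a'=a$.*

*Proof.* The set $\Omega$ is Zariski dense in $H(a)_{\mathbb C}$. This gives the first claim, and shows that $a'_\alpha=a_\alpha$.

Now suppose $\Omega\subset C(a')$, and let $\delta\in\Theta-\{\alpha\}$. The zero set of $f_\delta(a',\cdot)$ in $H(a')_{\mathbb C}=H(a)_{\mathbb C}$ misses $C(a')$. It is the union of the Schubert varieties of $s_\alpha s_\delta$ and $s_\delta s_\alpha$ relative to $a'$. Each of these is the Zariski closure of a real cell of dimension $N-2$.

Such a cell meets $C(a)$ in an open subset of itself that lies in $C(a)-\Omega$. The slit $C(a)-\Omega$ has dimension $N-n+1\le N-3$, so this subset is empty. Hence $f_\delta(a',\cdot)/f_\delta(a,\cdot)$ is an invertible regular function on $C(a)_{\mathbb C}$. That variety is a bundle of affine spaces over a projective variety, so the function is a constant $c$.

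It follows that $f_\delta(a',\cdot)-cf_\delta(a,\cdot)$ is divisible by $f_\alpha(a,\cdot)$. The quotient is a section of the line bundle of the non-dominant weight $\omega_\delta-\omega_\alpha$, and so it vanishes. Thus $a'_\delta=a_\delta$ for all $\delta\in\Theta$. □

## 4. Developing Maps of Positive Representations

For a continuous map $\xi:\partial\Gamma\to G/P$, define the *incidence space*
$$\mathcal I_\xi=\{(x,p)\in\partial\Gamma\times X\mid p\in C(\xi(x))\}.$$
It is a bundle over $\partial\Gamma$ with fiber $C$, hence a topological $N$-manifold. When $\xi$ is transverse, abbreviate $\kappa(x,y)=\kappa(\xi(x),\xi(y))$ and put
$$K_\xi=\{(x,p)\mid p\in\kappa(x,y)\text{ for some }y\ne x\}.$$
In this section $\rho$ is $\Theta$-positive with limit map $\xi$, and $\mathrm{dev}(x,p)=p$.

**Proposition 4.1** (Sweeping). *The map $\mathrm{dev}:\mathcal I_\xi\to X$ is a local homeomorphism.*

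*Proof.* By invariance of domain it suffices to prove injectivity near a point $(x,p)$. Normalize so that $\xi(t)=u(t)a_0$ near $x$, with $u(x)=1$ and $u(s)^{-1}u(t)\in U^-_{>0}$ for $s<t$. Consider $F(u,p')=f(ua_0,p')$ on a small neighborhood of $(1,p)$ in $U^-\times X$.

At a zero of $F$, its left-trivialized differential in $u$ is a nonzero multiple of $\theta_{u^{-1}p'}$, and the multiple has constant sign. This covector vanishes on $\mathfrak u_{-\delta}$ for $\delta\neq\alpha$ and has constant weak sign on $c_{-\alpha}$. Replace $F$ by $-F$ if needed. Then every left-invariant vector field from the cones defining $U^-_{\ge0}$ differentiates $F$ nonnegatively along $\{F=0\}$. By Nagumo's invariance criterion, the flows of these fields preserve $\{F\ge0\}$ while they remain in the neighborhood.

The cones contain no lines. So the total length of a product of their exponentials is bounded by a multiple of the norm of its image in the abelianization of $U^-$. In particular, a product close to $1$ has all partial products close to $1$.

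Suppose $F(u(s),p')=0$, with $s<t$ near $x$ and $p'$ near $p$. The above gives $F(u(s)w,p')\ge0$ for all $w\in U^-_{\ge0}$ near $1$. The element $w=u(s)^{-1}u(t)$ is interior to $U^-_{\ge0}$, and $F(\cdot,p')$ has no critical zeros. Hence $F(u(t),p')>0$, so $p'$ lies on at most one nearby hypersurface. □

**Proposition 4.2** (Closed Manifolds). *The quotient $M_\rho=(\mathcal I_\xi-K_\xi)/\Gamma$ is an $\mathbb S^{n-3}$-bundle over a $Y$-bundle over $\mathrm T^1S$, and $(\rho,\mathrm{dev})$ is a Schubert-foliated flag structure on it. If $\Theta=\Delta$, then $M_\rho=\mathrm T^1S\times\mathbb S^{N-3}$.*

*Proof.* The map $\xi$ selects signs for the cones at each pair $(\xi(x),\xi(y))$, continuously in $(x,y)$. The space of distinct pairs is connected, so these decorated pairs of flags lie in a single orbit $G/L^+$. Here $L^+\subset L$ is the stabilizer of the cones. In this proof only, put $\beta=\alpha$ if $\Theta=\{\alpha\}$.

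**Step 1** (Slicing). Each ruling maps $U$-equivariantly onto an affine space modelled on $\mathfrak u_\beta/(\mathfrak u_\beta\cap\bar\ell)$. Write $\bar p$ for the image of $p$, and $\bar\kappa(y)$ for the image of the point of $\kappa(x,y)$ in the same ruling.

Let $\bar c$ be the image of the interior of $c_\beta$. It is an open convex cone that does not contain $0$. This is clear if $\beta\neq\alpha$. If $\beta=\alpha$, then $\dim\mathfrak u_\alpha>1$, and $\mathfrak g_\alpha$ is annihilated by an extreme weight vector of the dual cone, so $\bar\ell$ misses the interior of $c_\alpha$. Positivity gives
$$\bar\kappa(y')-\bar\kappa(y)\in\bar c\qquad(y<y'\text{ in }\partial\Gamma-\{x\}).\tag{4.1}$$

We claim that each $(x,p)\in\mathcal I_\xi$ has exactly one $y\ne x$ with $\bar p-\bar\kappa(y)\in\partial\bar c$. Uniqueness follows from (4.1).

For existence, take $v$ with $v^+=x$, and let $y_-<v^-<y_+$ be the ends of the geodesic perpendicular to $v$. Write $p\in\exp(Z)\kappa(x,v^-)$ with $Z\in\mathfrak u^x$. By (4.1) and cocompactness, there is a uniform $\epsilon>0$ such that $\|Z\|_v<\epsilon$ implies
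$$\bar p-\bar\kappa(y_-)\in\bar c\qquad\text{and}\qquad\bar\kappa(y_+)-\bar p\in\bar c.$$
By (2.1), flowing $v$ forward arranges $\|Z\|_v<\epsilon$. The required $y$ then lies between $y_-$ and $y_+$. It depends continuously on $(x,p)$, because lying in $\bar c$ and lying outside its closure are open conditions.

So $C(\xi(x))$ is the disjoint union of slices $E(x,y)\supset\kappa(x,y)$. These are translates of a single $L^+$-invariant closed set $E\subset C$. Thus $\mathcal I_\xi$ is a bundle over the distinct pairs $(x,y)$, with structure group $L^+$ and fiber $E$. The set $K_\xi$ is the closed subbundle with fiber $Lp_0$.

The center of $L^\circ$ contains a one-parameter group of *dilations* that scale every $\mathfrak u_\delta$ equally. Projection along a vector of $\bar c$ identifies $\partial\bar c$ with a hyperplane and commutes with scaling. So in the coordinates of §3.1, the set $E$ meets each ruling in a copy of $\mathbb R^{n-2}$ on which dilations act with positive weights. The quotient $\Sigma$ of $E-Lp_0$ by dilations is therefore an $\mathbb S^{n-3}$-bundle over $Y$.

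**Step 2** (Fibering). The pair $(\xi(v^+),\xi(v^-))$ grades $\mathfrak u^{v^+}$. Choose continuous invariant Euclidean norms $\|\cdot\|_v$ for which the grading is orthogonal. After the usual averaging along the flow, (2.1) holds with constant $1$. For $p\in E(v^+,v^-)$ put
$$r_v(p)=\min\{\|Z\|_v \mid p\in\exp(Z)\kappa(v^+,v^-)\}.$$

If $p$ is not in the core, then $t\mapsto r_{v_t}(p)$ decreases strictly from $\infty$ to $0$. This identifies $\mathcal I_\xi-K_\xi$ equivariantly with
$$\{(v,p)\mid p\in E(v^+,v^-),\ r_v(p)=1\}.$$
For fixed $v$, the function $r_v$ also increases strictly from $0$ to $\infty$ along dilation orbits. So this set is the bundle over $\mathrm T^1\mathbb H^2$ with structure group $L^+$ and fiber $\Sigma$. It descends to $\mathrm T^1S$.

If $\Theta=\Delta$, then $Y$ is a point and $n=N$. Since $G$ is center-free, $L^+$ is the identity component of the split torus. It is contractible, so the bundle is trivial.

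**Step 3** (Slits). The leaf of $x$ develops homeomorphically onto $C(\xi(x))-\bigcup_y\kappa(x,y)$. By Step 1, the cores form a properly embedded copy of $Y\times(\partial\Gamma-\{x\})$ satisfying condition (1). The claim of Step 1, with any $\delta\neq\alpha$ in place of $\beta$, is condition (2).

For $G=\mathrm{PSL}_{2m+1}(\mathbb R)$, positivity also makes $y\mapsto\varphi_\alpha(\xi(y))$ strictly monotone. So condition (3) follows from Lemma A.2. □

## 5. Foliation Rigidity

We now show that there are no other examples.

**Theorem 5.1** (Rigidity). *The holonomy $\rho$ of a Schubert-foliated flag structure is $\Theta$-positive, and the structure is equivalent to that of $M_\rho$.*

Fix such a structure for the rest of the section.

**5.1. The Curve of Flags.** By Lemma 3.2, there is a unique flag $\xi(x)$ such that $\Omega_x=\mathrm{dev}(\widehat M_x)$ is a slit hypersurface in $C(\xi(x))$. Uniqueness makes $\xi$ equivariant.

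**Lemma 5.2** (Continuity). *The map $\xi$ is continuous.*

*Proof.* Suppose $x_j\to x$ and $\xi(x_j)\to a$. The map $\widehat M\to\partial\Gamma$ is a fiber bundle, so $\Omega_x\subset H(a)$. Hence $H(a)=H(\xi(x))$. Write $\xi(x_j)=g_ja$ with $g_j\to1$.

Take a closed $(N-1)$-disk $D\subset\widehat M_x$ about a point $m$, and disks $D_j\subset\widehat M_{x_j}$ converging to it. The disks $g_j^{-1}\mathrm{dev}(D_j)$ lie in $C(a)\subset H(\xi(x))$ and converge uniformly to $\mathrm{dev}(D)$. So they eventually lie in the manifold $C(\xi(x))$, and by degree theory they contain $\mathrm{dev}(m)$. Thus $\Omega_x\subset C(a)$, and $a=\xi(x)$ by Lemma 3.2. □

The map sending $m\in\widehat M_x$ to $(x,\mathrm{dev}(m))$ is now a continuous injection of $N$-manifolds. We use it to regard $\widehat M$ as an open subset of $\mathcal I_\xi$, and we let $K$ be its complement. Our goal is to show that $\xi$ is positive and $K=K_\xi$.

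A *forward direction* of a continuous curve at $s$ is a limit, in a chart, of normalized nonzero chords from $s$ to $t_j$, where $t_j\downarrow s$. *Backward directions* are defined in the same way with $t_j\uparrow s$.

**Lemma 5.3** (No Backtracking). *Write $\xi(t)=g(t)a_0$ on an interval, with $g$ continuous, and use $g(t)$ to identify the tangent space of $G/P_\alpha$ at $\xi_\alpha(t)$ with $\mathfrak g/\mathfrak p_\alpha$. Then $\xi_\alpha$ has forward and backward directions at every point. For a single sign $\varepsilon$, the former lie in $\varepsilon c_{-\alpha}$ and the latter in $-\varepsilon c_{-\alpha}$.*

*Proof.* Let $(x,p)\in\widehat M$. Since $\mathrm{dev}$ is a local homeomorphism, for $p'$ near $p$ the function $t\mapsto f(\xi(t),p')$ has exactly one zero near $x$. In particular $\xi_\alpha(t)\ne\xi_\alpha(x)$ for $t\neq x$ near $x$, so directions exist.

The function $f(\xi(\cdot),p)$ changes sign at $x$. Otherwise a suitable $p'$ would give two zeros, because $f(\xi(x),\cdot)$ takes both signs near $p$. Normalize $f$ so that its differential is a positive multiple of $\theta_p$, and let $\varepsilon(x,p)$ be its sign just after $x$. Then $\varepsilon$ is locally constant. Forward directions $Z$ at $x$ satisfy $\varepsilon(x,p)\theta_p(Z)\geq0$, and backward ones satisfy the opposite inequality.

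If $n\ge4$, the slit has codimension at least two, so leaves are connected and $\varepsilon$ is constant. If $n=3$, then $U$ is abelian and $\theta_p$ depends only on the ruling. Were both signs to occur on one ruling, they would occur on all nearby rulings. Then $\theta_p(Z)$ would vanish for an open set of $p$, hence for all $p$ by analyticity, forcing $Z=0$. So $\varepsilon$ is constant in this case too.

As $\Omega_x$ is dense in $C(\xi(x))$, the Cone Lemma finishes the proof. □

**Lemma 5.5** (Cores Omitted). *If $\rho$ is $\Theta$-Anosov with limit map $\xi$, then $K_\xi\subset K$. If $\xi$ is also positive, then $K_\xi=K$.*

*Proof.* Suppose $(x,p)\in\widehat M$ with $p\in\kappa(x,y)$. Let $v_j$ tend to $y$ along the geodesic from $y$ to $x$. After passing to a subsequence, there are $\gamma_j\to\infty$ in $\Gamma$ such that $\gamma_jv_j$ converges and $\gamma_j(x,p)$ converges to a point $(x',p')$ of the limiting core.

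Every ruling meets $\widehat M$, so we may choose $Z'\in\mathfrak u^{x'}$ with $(x',\exp(Z')p')\in\widehat M$. Choose $Z_j\in\mathfrak u^x$ with $\mathrm{Ad}\rho(\gamma_j)Z_j\to Z'$. The norms $\|Z_j\|_{v_j}$ are bounded, so $Z_j\to0$ by (2.1). The points $(x,\exp(Z_j)p)$ and their images under $\gamma_j$ then both converge in $\widehat M$. This contradicts properness of the action.

If $\xi$ is positive, then $K_\xi$ and $K$ each meet every ruling in a properly embedded line. One such line cannot strictly contain another. □

So Thm. 5.1 reduces to showing that $\xi$ is positive.

**5.2. The Hermitian Case.** Suppose $\Theta=\{\alpha\}$. On a small interval $J$, write $\xi(t)=\exp(Z(t))a_0$ with $Z(t)\in\mathfrak u^-$. By Lemmas 5.3 and A.3, up to a global sign, $Z(t)-Z(s)\in c_{-\alpha}$ for $s<t$.

We claim that distinct points of $J$ have transverse images. Suppose this fails for $x<x'$, and normalize $Z(x)=0$. By (P2), $Z(x')\in\partial c_{-\alpha}$. As $Y$ is compact, some $\theta_p$ vanishes on $Z(x')$. After applying an element of $L^\circ$, we may take $p=p_0$. By monotonicity, the $\mathfrak g_{-\alpha}$-component of $Z(t)$ vanishes for all $t\in[x,x']$.

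Grade $\mathfrak g$ by the coroot $\alpha^\vee$. The root system has type $C$ and $\alpha$ is long. So $\mathfrak u$ has degrees $0,1,2$, and $\mathfrak g_{\pm\alpha}$ are the parts of degree $\pm2$. Write $Z(t)=Z_0+Z_{-1}$.

Rescaling by $\exp(\mathbb R\alpha^\vee)$ shows that $Z_{-1}\in c_{-\alpha}$. The element $-1$ of the $\mathrm{SL}_2(\mathbb R)$ attached to $\alpha$ lies in $L$ and fixes $e_\alpha$, so it preserves $c_{-\alpha}$. It also negates $Z_{-1}$. Hence $Z_{-1}=0$.

For $u\in U$, the element $u^{-1}\exp Z(t)$ therefore does not lower degrees in $V_\alpha$. The weight $\omega_\alpha-\alpha$ has smaller degree than $\omega_\alpha$, so
$$f(\xi(t),up_0)=0\qquad(u\in U,\ t\in[x,x']).$$
The ruling $Up_0$ meets $\Omega_x$, so this contradicts local injectivity of $\mathrm{dev}$. The claim follows.

Any two points of $\partial\Gamma$ can be moved into $J$ by $\Gamma$, so $\xi$ is transverse. Lemmas 5.3 and A.3 now apply on each interval $\partial\Gamma-\{z\}$, and $\xi$ is positive by (P2).

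**5.3. The Remaining Cases.** Suppose $\Theta\ne\{\alpha\}$. The main work is to show that $\rho$ is Anosov.

Let $\pi:\widehat M\to\mathbb H^2$ be the projection, which is proper and equivariant. We measure distances between points of $\widehat M$ after applying $\pi$. Choose a continuous equivariant map from $\mathbb H^2$ to the symmetric space of $G$. Each $o\in\mathbb H^2$, and so each $m\in\widehat M$, then determines a Riemannian metric on $X$ and a Euclidean norm on $\mathfrak g$ and its subquotients. The metric is round on each circle $\mathbb L_p$.

A *level* is a level set of $\varphi_\beta$ in a leaf of $\widehat M$. A *plaque* is a level set of $\varphi_\beta$ in a ruling. Plaques are copies of $\mathbb R^{n-2}$, and they are the orbits of the subgroup with Lie algebra $\mathfrak u'=\ker(\mathfrak u^x\to\mathfrak u_\beta)$. By condition (2), each plaque contains exactly one point of $K$, which we call its *puncture*. Levels are connected, because $n-2\ge2$.

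**Step 1** (Punctures Continuous). *The puncture depends continuously on the plaque.*

*Proof.* For fixed $x$, the slit projects to the space $Y\times\mathbb R$ of plaques by a continuous bijection. This is a homeomorphism by invariance of domain, so the punctures form a continuous section.

Fix a height, and let $D$ be a thin closed disk bundle over $Y$ about the punctures at that height. The closed manifold $\partial D$ is a deformation retract of $\widehat M_x$, so it is nonzero in homology modulo $2$.

Trivialize $\mathcal I_\xi$ near $x$, and move $D$ to a copy $D'$ at a nearby point $x'$ and a nearby height. Since $K$ is closed, $\partial D'$ misses $K$. Since $Y$ is connected, the punctures there lie all inside $D'$ or all outside it. In the second case $\partial D'$ bounds in $\widehat M_{x'}$. This is impossible, because $\widehat M\to\partial\Gamma$ is a fiber bundle and $\partial D'$ is homotopic to $\partial D$ over a small interval. □

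**Step 2** (Nested Spheres). *Each level projects to within uniform Hausdorff distance of a geodesic. Towards one of its ends, which we call the* outer *end, the norms decay uniformly exponentially on*
$$\mathfrak u_{\alpha+\beta},\qquad \mathfrak u_\delta\ \ (\delta\ne\alpha,\beta),\qquad \mathfrak u_\alpha/\bar\ell\ \ (\text{for every ruling}).$$

*Proof.* For $m$ and $m'$ in the same level, let $k(m')$ be the puncture in the plaque of $m'$, and put
$$r_m(m')=\min\{\|Z\|_m\mid Z\in\mathfrak u',\ m'=\exp(Z)k(m')\}.$$
Extend $r_m$ by zero to the punctures. By Step 1 and compactness of $M$, each shell $\{R^{-1}\le r_m\le R\}$ lies within a distance of $m$ that depends only on $R$. Conversely, points of the level at bounded distance from $m$ lie in a shell with bounded $R$. Also, $\{m\}\cup\{r_m=1\}$ is contained in a connected subset $T_m$ of the level of uniformly bounded diameter.

Fix $R>1$, and let $m,m'$ be far apart in terms of $R$. Then $T_{m'}$ misses the $R$-shell of $m$. So either $r_m>R$ on $T_{m'}$, or $r_m<R^{-1}$ on $T_{m'}$. The same holds with $m$ and $m'$ exchanged.

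The second alternative cannot hold both times. Indeed, follow a proper ray in a plaque from its puncture. At the last point where $\min(r_m,r_{m'})\le1$, one of the two functions equals $1$ and the other is at least $1$.

So, after exchanging the points if necessary, $r_m>R$ on $\{r_{m'}=1\}$. We then say that $m'$ is *outside* $m$. In each plaque the set $\{r_m\le R\}$ is connected and contains the puncture. Hence
$$\{r_m\le R\}\subset\{r_{m'}<1\}.\tag{5.1}$$

The algebra $\mathfrak u'$ has the abelian quotient $Q=\mathfrak u_{\alpha+\beta}\oplus\bigoplus_{\delta\neq\beta}\mathfrak u_\delta$. The plaque with puncture $k$ maps onto $Q/\ell_k$, and the sublevel sets of $r_m$ map onto the balls of the quotient norm. So (5.1) gives
$$\|\cdot\|_{m'}\le R^{-1}\|\cdot\|_m\quad\text{on }Q/\ell_k.\tag{5.2}$$
The spaces $\mathfrak u_\delta$ and $\mathfrak u_\alpha/\bar\ell_k$ in the statement are quotients of $Q/\ell_k$. The space $\mathfrak u_{\alpha+\beta}$ embeds in it, with uniformly bounded distortion by compactness.

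Let $h(m)$ be the logarithm of the norm at $m$ of a fixed generator of the top exterior power of $\mathfrak u_{\alpha+\beta}$. It is continuous and coarsely Lipschitz on the leaf. For $R$ large, (5.2) gives $h(m')\le h(m)-1$ whenever $m'$ is outside $m$. Therefore points of a level whose $h$-values differ by less than $1$ are uniformly close.

Taking $r_m(m')$ very large, or very small, shows that $h$ can always be lowered, or raised, by $1$. So $h$ maps the connected level onto $\mathbb R$, and it is a uniform quasi-isometry. The Morse lemma gives the geodesic. The outer end is the one where $h\to-\infty$, and iterating (5.2) gives the decay. □

**Step 3** (Transverse Coordinate). *Along an end $y\neq x$ of a level in $\widehat M_x$, the norm of some vector of $\mathfrak u_\alpha$ tends to infinity.*

*Proof.* Take a forward and a backward direction of $\xi_\alpha$ at $x$. By Lemma 5.3 they lie in $\mathfrak u_{-\alpha}$, where $\theta_p$ depends only on the ruling. By analyticity, the level has a puncture $k$ for which $\theta_k$ is nonzero on both. The two values have opposite signs.

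Let $I$ be a small interval about $x$ whose closure omits $y$. In the notation of §3.3, $\psi_k(\xi(I))$ contains a neighborhood of $k$ in $\mathbb L_k$. Let $m_j$ tend to $y$ in the level. The visual diameter of $I$ from $\pi(m_j)$ tends to zero. By Step 1 and cocompactness, the diameter of $\psi_k(\xi(I))$ in the metric of $m_j$ tends to zero as well.

If round metrics on a projective line shrink a fixed neighborhood of a point to diameter zero, then they shrink the tangent vectors at that point to zero. So the norm on $\mathrm T_k\mathbb L_k$ tends to zero. By §3.3 and cocompactness, the norm on $\bar\ell_k\subset\mathfrak u_\alpha$ is uniformly comparable to its reciprocal. □

**Step 4** (Outer Ends). *The outer end of every level in $\widehat M_x$ is $x$.*

*Proof.* We first show that the outer end is the same for all levels in a leaf. If some level has outer end $y\ne x$, take $m_j\to y$ in it. The norm on $\mathfrak u_{\alpha+\beta}\cong\mathfrak u_\alpha\otimes\mathfrak u_\beta$ tends to zero by Step 2, while a vector of $\mathfrak u_\alpha$ grows by Step 3. So the norm on $\mathfrak u_\beta$ tends to zero.

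The difference in height to any other level of the leaf is a fixed vector of $\mathfrak u_\beta$. That level therefore contains points $\exp(Z_j)m_j$ with $\|Z_j\|_{m_j}\to0$. By cocompactness these are at bounded distance from $m_j$. They tend to $y$, and $h\to-\infty$ along them, so the second level also has outer end $y$.

Thus outer ends define an equivariant map $\eta:\partial\Gamma\to\partial\Gamma$. It is continuous, because levels are uniform quasi-geodesics and any compact part of a level is approximated by nearby levels.

For $\gamma\ne e$, the point $\eta(\gamma^+)$ is fixed by $\gamma$. Suppose it equals $\gamma^-$. For $x\ne\gamma^-$ we then have $\gamma^j\eta(x)=\eta(\gamma^jx)\to\gamma^-$, which forces $\eta(x)=\gamma^-$. So $\eta$ is constant, contrary to equivariance. Hence $\eta$ fixes every attracting point and is the identity. □

**Step 5** (Anosov Property). *The representation $\rho$ is $\Theta$-Anosov with limit map $\xi$.*

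*Proof.* Every geodesic from a point $y$ to $x$ is shadowed by a level of $\widehat M_x$. To see this, take levels through points of the leaf tending to $y$. By Step 4 their geodesics converge to the given one. So these levels meet a fixed compact set, and a limit of them shadows the geodesic.

We claim that the norms on each $\mathfrak u_\delta$ decay uniformly exponentially along the geodesic flow. For $\delta\ne\alpha,\beta$ this is Step 2.

For $\delta=\alpha$ there are two cases. If $\dim\mathfrak u_\alpha>1$, the lines $\bar\ell$ are not all equal. The norm on $\mathfrak u_\alpha$ is then uniformly comparable to the supremum of the norms on the quotients $\mathfrak u_\alpha/\bar\ell$, and Step 2 applies again. If $\dim\mathfrak u_\alpha=1$, the norm tends to infinity along every backward ray by Step 3, and §2.1 makes the rate uniform.

For $\delta=\beta$, any two levels of $\widehat M_x$ eventually pass within a uniform distance of every point of a ray to $x$. By cocompactness, the norm there of their difference in height is at most a uniform constant. This difference can be any vector of $\mathfrak u_\beta$. So the norm on $\mathfrak u_\beta$ tends to zero along every forward ray, and §2.1 applies again.

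Now let $\gamma\ne e$. The element $\rho(\gamma)$ fixes $\xi(\gamma^+)$. By the claim, its eigenvalues on each $\mathfrak u_\delta$ have modulus at least $e^{c|\gamma|}$, where $|\gamma|$ is the translation length and $c>0$ is uniform. So $\xi(\gamma^+)$ is its attracting flag, and each $\delta\in\Theta$ is at least $c|\gamma|$ on its Jordan projection. Thm. 2.1 shows that $\rho$ is $\Theta$-Anosov. Its limit map agrees with $\xi$ on a dense set, hence everywhere. □

**Step 6** (Heights of the Limit Curve). *For $x\in\partial\Gamma$ and $\delta\ne\alpha$, the height $y\mapsto\varphi_\delta(\xi(y))$ relative to $\xi(x)$ is injective on $\partial\Gamma-\{x\}$. If $G=\mathrm{PSL}_{2m+1}(\mathbb R)$, this also holds for $\delta=\alpha$.*

*Proof.* By Lemma 5.5, $\kappa(x,y)$ is the set of punctures of the level of height $\varphi_\beta(\xi(y))$. Let $v$ lie on the geodesic from $y$ to $x$. Define $r$ as in Step 2, using the norm at the foot of $v$. The set $\{r=1\}$ is a compact subset of the level, and it depends continuously and equivariantly on $v$. So it stays at bounded distance from $v$.

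The level therefore has ends $x$ and $y$, and its height determines $y$. Hence, in any ruling, the points of $\kappa(x,y)$ move injectively along the slit as $y$ varies. Condition (2) gives the first claim. Condition (3) and Lemma A.2 give the second. □

**Step 7** (Conclusion). *The map $\xi$ is positive.*

*Proof.* Fix $z$, and normalize so that $\xi(z)=a_0$ and $\xi(t)=u(t)b_0$. We check condition $(\mathrm T_\delta)$ of the appendix for each $\delta\in\Theta$.

Step 6 and Lemma A.1 give it for $\delta\ne\alpha$, and also for $\delta=\alpha$ when $G=\mathrm{PSL}_{2m+1}(\mathbb R)$. In all other cases $\alpha^*=\alpha$. Apply Lemma 5.3 with $g(t)=u(t)w_0$, where $w_0$ represents the longest element of the Weyl group. Since $\mathrm{Ad}(w_0)$ identifies $\mathfrak g/\mathfrak p_\alpha$ with $\mathfrak n_\alpha$ and carries $c_{-\alpha}$ to $\pm c_\alpha$, we obtain $(\mathrm T_\alpha)$.

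By Lemma A.3, $u(s)^{-1}u(t)\in U_{\ge0}$ for $s<t$. Limit maps are transverse, so these elements lie in $U_{>0}$ by (P2). □

Together with §5.2 and Lemma 5.5, this proves Thm. 5.1.

## 6. The Moduli Space

*Proof of Thms. A and B.* Prop. 4.2 and Thm. 5.1 show that holonomy is a bijection onto the conjugacy classes of positive representations, and they give Thm. B. Holonomy is continuous by definition of the topology.

For continuity of the inverse, fix a positive representation. Positivity is open and $\mathrm{Hom}(\Gamma,G)$ is semialgebraic, so it has a small contractible neighborhood $\mathcal N$ consisting of positive representations. Limit maps vary continuously on $\mathcal N$. After shrinking $\mathcal N$, the norms in the proof of Prop. 4.2 can be chosen continuously as well.

That proof then produces a $\Sigma$-bundle over $\mathcal N\times\mathrm T^1S$. As $\mathcal N$ is contractible, it is pulled back from $\mathrm T^1S$. So we obtain a continuous family of developing maps on a fixed manifold, which is a continuous local section of the holonomy map. □

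Cors. C and D are the first two families of §2.2, using §2.3 and the last assertion of Prop. 4.2.

## Appendix A. Three Lemmas on Curves

Let $u$ be a continuous curve in $U$, and put $Z(s,t)=\log(u(s)^{-1}u(t))$. We regard forward directions of $u$ as vectors in $\mathfrak u$, by left translation. For $\delta\in\Theta$, consider the following condition.

$(\mathrm T_\delta)$ *For one choice of sign of $c_\delta$, the $\mathfrak n_\delta$-component of every forward direction of $u$ lies in $c_\delta$.*

In the first two lemmas, $\xi$ is the limit map of a $\Theta$-Anosov representation, normalized so that $\xi(z)=a_0$ and $\xi(t)=u(t)b_0$.

**Lemma A.1** (Tangency). *Let $\dim\mathfrak u_\delta=1$. Suppose that for every $x$, the height $y\mapsto\varphi_\delta(\xi(y))$ relative to $\xi(x)$ is injective. Then, as $t\to s$, the $\mathfrak n_\delta$-component of $Z(s,t)$ is $Z_\delta+o(\|Z_\delta\|)$, where $Z_\delta$ is its $\mathfrak u_\delta$-component. In particular $(\mathrm T_\delta)$ holds.*

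*Proof.* We may assume $u(s)=1$. Let $v(t)$ be the vector on the geodesic from $s$ to $z$ at the foot of the perpendicular from $t$. By cocompactness on triples and the hypothesis, $\|Z(s,t)\|_{v(t)}$ is bounded above and $\|Z_\delta\|_{v(t)}$ is bounded below.

Flow forward from $v(t)$ to a fixed vector. The time needed tends to infinity as $t\to s$. The norm on the line $\mathfrak u_\delta$ is multiplied by some factor $\lambda(t)$. Every other graded piece of $\mathfrak n_\delta$ is spanned by iterated brackets of $\mathfrak u_\delta$ with further pieces of $\mathfrak u$. By (2.1), norms on it are multiplied by at most $o(\lambda(t))$. This is the first claim. For $s<t$, the sign of $Z_\delta$ is constant by monotonicity. □

**Lemma A.2** (Slope). *Let $G=\mathrm{PSL}_{2m+1}(\mathbb R)$, and suppose the hypothesis of Lemma A.1 holds for $\beta$. Then $t\mapsto\kappa(z,t)$ projects to a strictly convex curve in $\Pi$ if and only if $t\mapsto\varphi_\alpha(\xi(t))$ is injective.*

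*Proof.* The curve is the projection of $u(t)$. By Lemma A.1, the $(\alpha+\beta)$-component of $Z(s,t)$ is $o(Z_\beta)$. Multiplying in the Heisenberg group, the displacement in $\Pi$ from $s$ to $t$ is
$$Z_\beta\big(e_\beta+\varphi_\alpha(\xi(s))\,e_{\alpha+\beta}+o(1)\big).$$
So the curve is the graph of a $C^1$ function with derivative $\varphi_\alpha(\xi(s))$. Such a graph is a strictly convex curve exactly when its derivative is injective. □

**Lemma A.3** (Integration). *If $(\mathrm T_\delta)$ holds for every $\delta\in\Theta$, then $u(s)^{-1}u(t)\in U_{\geq0}$ for $s<t$. The same is true with $U^-$ in place of $U$.*

*Proof.* Each graded piece of $\mathfrak u$ lies in some $\mathfrak n_\delta$. So all forward directions lie in the cone $\mathfrak c=\bigoplus_\delta c_\delta$. Put
$$\mathfrak c_\epsilon=\{Z\mid \mathrm{dist}(Z,\mathfrak c)\le\epsilon\|Z\|\},$$
and let $U_\epsilon$ be the closed semigroup generated by $\exp\mathfrak c_\epsilon$.

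For each $t$, we have $Z(t,t')\in\mathfrak c_\epsilon$ for all $t'$ slightly larger than $t$. The set of $t\ge s$ with $u(s)^{-1}u(t)\in U_\epsilon$ is therefore closed, contains $s$, and contains a right neighborhood of each of its points. So it contains every $t\geq s$.

Choose a linear form $\lambda$ on $\mathfrak u$ that vanishes on $[\mathfrak u,\mathfrak u]$ and satisfies $\lambda(Z)\ge\|Z\|$ on $\mathfrak c_\epsilon$ for all small $\epsilon$. Then $\lambda\circ\log$ is a homomorphism. A product $w=\prod\exp Z_i$ with $Z_i\in\mathfrak c_\epsilon$ thus has $\sum\|Z_i\|\le\lambda(\log w)$.

Replacing each $Z_i$ by a nearest point of $\mathfrak c$ moves $w$ by $O(\epsilon)$, with a constant depending only on a bound for $\lambda(\log w)$. Hence $\bigcap_\epsilon U_\epsilon=U_{\ge0}$. □
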